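\documentclass[letterpaper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{hyperref}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\CP{\mathbb{CP}}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\FF{\mathcal F}
\def\cP{\mathcal P}
\def\cS{\mathcal S}
\def\EM{\mathbf K}
\let\phi\varphi
\def\pair#1{{\langle #1\rangle}}
\def\cf{\emph{cf.}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\lin}{lin}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\DK}{DK}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
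\numberwithin{equation}{section}

\begin{document}

\title{Toric varieties with prescribed homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that for every~$k$ there is a $k$-connected complete toric variety.
  We also show that in any finite range of degrees, a product of
  simply connected Eilenberg--Mac\,Lane spaces of finite type with
  sufficiently many copies of~$\CP^\infty$ has the homotopy type of a projective
  toric variety. In particular, the homotopy groups $\pi_3$,~\ldots,~$\pi_k$
  of a projective toric variety can be arbitrary finitely generated abelian
  groups. No primes are inverted in these statements.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Let $\Sigma$ be a complete rational fan and $X_\Sigma$ the associated
complex toric variety, with its metric topology.
It is the homotopy colimit of a diagram of compact tori indexed by~$\Sigma$,
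see \cite{WZZ} and~\cite[Cor.~2.3]{Franz}, and it is simply connected
\cite[Sec.~3.2]{Fulton}. In this paper we ask which homotopy types
arise in this way, in degrees that are small compared with the dimension.

In the familiar cases the answer is very restricted.
If $X_\Sigma$ is smooth, then its cohomology ring is generated in degree~$2$.
More generally, if the integral cohomology is concentrated in even degrees,
then it has no torsion, and the equivariant cohomology is the ring of piecewise
polynomials on~$\Sigma$, by results of Franz~\cite[Thm.~1.3, Prop.~1.5]{Franz}.
A first sign that general fans behave differently is due to
Eikelberg~\cite{Eikelberg}, who found a complete toric threefold
with $H^2(X_\Sigma;\Z)=\Pic X_\Sigma=0$.
(See also~\cite{BBFK}, and \cite[Sec.~6]{PerlingSchroeer} for examples with trivial
Picard group in all higher dimensions.)
Our first result says that any finite number of degrees can be emptied in this way,
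torsion included.

\begin{theorem}\label{connected}
  For every~$k$ there is a $k$-connected complete toric variety.
\end{theorem}

The dimension of our examples is bounded by a polynomial in~$k$.
They are necessarily non-projective for~$k\ge2$ because an ample class
does not vanish in cohomology.

For the same reason, the approximation of the classifying space of a finite
group by smooth projective varieties, due to Godeaux and Serre,
comes with an extra factor~$\CP^\infty$, see~\cite{AtiyahHirzebruch} and,
for reductive groups, \cite{Ekedahl}. We prove a toric analogue for the higher
Eilenberg--Mac\,Lane spaces. Recall that a map is \emph{$k$-connected}
if it is bijective on~$\pi_i$ for~$i<k$ and surjective on~$\pi_k$.

\begin{theorem}\label{EM}
  Let $\Gamma_2$,~\ldots,~$\Gamma_k$ be finitely generated abelian groups.
  For all sufficiently large~$b$ there is a projective toric variety~$X$
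  with a $(k+1)$-connected map
  \begin{equation*}
    X\to K(\Gamma_2,2)\times\dots\times K(\Gamma_k,k)\times(\CP^\infty)^b.
  \end{equation*}
  In particular, $\pi_2(X)\cong\Gamma_2\oplus\Z^b$ and
  $\pi_i(X)\cong\Gamma_i$ for~$3\le i\le k$.
\end{theorem}

Singularities cannot be avoided here, even outside the toric world:
the third Betti number of~$K(\Z,3)\times(\CP^\infty)^b$ is odd.
The following consequence shows how far the cohomology of
a general projective toric variety is from the situation in~\cite{Franz}.

\begin{corollary}\label{universal}
  Let $Y$ be a finite CW~complex and $\Gamma$ a finitely generated abelian group.
  There are a projective toric variety~$X$ and a map~$Y\to X$ such that
  $H^i(X;\Gamma)\to H^i(Y;\Gamma)$ is surjective for all~$i\ge2$.
\end{corollary}

Hence an identity between cup products and Steenrod operations
which holds for classes of degree at least~$2$ on all projective toric varieties
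holds for such classes on all finite complexes.

We do not know whether the factors~$\CP^\infty$ in Theorem~\ref{EM}
can be removed if one asks only for a complete variety.
Theorem~\ref{connected} does this when all~$\Gamma_i$ vanish.
They can be removed if one gives up completeness:

\begin{corollary}\label{quasi-projective}
  Let $\Gamma_2$,~\ldots,~$\Gamma_k$ be finitely generated abelian groups.
  There is a simply connected quasi-projective toric variety~$X$
  with $\pi_i(X)\cong\Gamma_i$ for~$2\le i\le k$.
\end{corollary}

Both theorems rest on a description of toric varieties
which is Gale dual to the one in~\cite{Franz}.
If one repeats each homogeneous coordinate of a toric variety many times,
then its homotopy type converges to the orbit space~$B\FF$ of the universal space
for a family~$\FF$ of subgroups of a torus. These spaces are introduced in
Section~\ref{families}, and the convergence is established in Section~\ref{weights}.
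Up to factors~$\CP^\infty$, every family occurs:

\begin{theorem}\label{all-families}
  Let $\FF$ be a finitely generated family of closed subgroups of a compact torus.
  There is a number~$b$ such that for every~$k$ some projective toric variety
  admits a $k$-connected map to~$B\FF\times(\CP^\infty)^b$.
\end{theorem}

The proof of Theorem~\ref{connected} appears in Section~\ref{proof-connected}.
It uses a generalization of Eikelberg's fan built from diagonally dominant
matrices, together with an arithmetic choice of these matrices
which removes the torsion caused by finite isotropy groups.
Theorem~\ref{all-families} is proved in Section~\ref{completions}.
In Section~\ref{proof-EM} we approximate Eilenberg--Mac\,Lane spaces
by spaces~$B\FF$ and deduce Theorem~\ref{EM} and its corollaries.

\section{Families of subgroups}\label{families}

\noindent
Let $G$ be a compact torus. A \emph{family} is a non-empty set~$\FF$ of closed
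subgroups of~$G$ which contains all closed subgroups of its members.
It is \emph{generated} by $H_1$,~\ldots,~$H_s$ if it consists of the closed subgroups
of these groups. There is a $G$-CW~complex~$E\FF$, unique up to
$G$-homotopy equivalence, such that $(E\FF)^H$ is contractible for~$H\in\FF$ and
empty otherwise, \cf~\cite[Sec.~I.6]{tomDieck}. We write
\begin{equation}
  B\FF=E\FF/G
\end{equation}
for the ordinary orbit space. If we consider $\FF$ as a family of subgroups
of~$G\times(S^1)^b$, then $E\FF$ gets multiplied by~$(S^\infty)^b$,
and $B\FF$ by~$(\CP^\infty)^b$.

In the next two lemmas, $\cP$ denotes a non-empty collection of subsets
of a finite set~$I$ which is closed under unions. It has a largest element,
so that its order complex is contractible. In diagrams over~$\cP$ the maps go
from larger to smaller sets. A homotopy colimit of simply connected spaces over~$\cP$
is simply connected by van Kampen's theorem.

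\begin{lemma}\label{hocolim}
  Let $H_R\subset G$, $R\in\cP$, be closed subgroups such that
  $H_{R\cup R'}=H_R\cap H_{R'}$, and let $\FF$ be the family they generate. Then
  \begin{equation*}
    B\FF\simeq\hocolim_{R\in\cP}B(G/H_R).
  \end{equation*}
\end{lemma}

\begin{proof}
  The right-hand side is the orbit space of~$E=\hocolim_R E(G/H_R)$.
  The fixed point set~$E^H$ is a homotopy colimit of contractible spaces over
  the poset of all~$R$ with~$H\subset H_R$. This poset is empty
  if~$H\notin\FF$, and otherwise it has a largest element.
  So $E$ is a model for~$E\FF$.
\end{proof}

The spaces in the following lemma are closely related to the
polyhedral products of~\cite{BBCG}.

\begin{lemma}\label{polyhedral}
  Assume that every subset of~$I$ with at most $k$~elements
  is disjoint from some member of~$\cP$. For any compact tori~$T_i$, $i\in I$, the space
  \begin{equation*}
    \hocolim_{R\in\cP}\,\prod_{i\in R}BT_i,
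  \end{equation*}
  formed with the projection maps, is $(2k+1)$-connected.
\end{lemma}

\begin{proof}
  Consider the homology spectral sequence of the homotopy colimit.
  The homology of~$\prod_{i\in I}BT_i$ is concentrated in even degrees and
  has a basis dual to the monomials in cohomology. A monomial involving
  exactly the factors~$i\in J$ gives a direct summand of the coefficient
  system which is $\Z$ for~$R\supset J$ and zero otherwise.
  Its contribution to the $E^2$~term is the relative homology~$H_*(\cP,\cP_J)$
  of order complexes, where $\cP_J=\{R\in\cP:R\not\supset J\}$.

  For a monomial of positive degree at most~$2k$ we have $1\le|J|\le k$.
  Choose $R_0\in\cP$ disjoint from~$J$. Then $R\mapsto R\cup R_0$ maps $\cP_J$ to itself,
  and the inclusions $R\subset R\cup R_0\supset R_0$ contract $\cP_J$.
  Hence $E^2_{pq}=0$ for~$0<q\le 2k+1$. The row~$q=0$ is the homology of a point,
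  and we conclude with the Hurewicz theorem.
\end{proof}

\begin{lemma}\label{prime-to-p}
  Let $\FF'\subset\FF$ be families and $p$ a prime. If every~$K\in\FF$ contains
  some~$K'\in\FF'$ of finite index prime to~$p$, then
  $H_*(B\FF';\F_p)\cong H_*(B\FF;\F_p)$.
\end{lemma}

\begin{proof}
  Since $E\FF\times E\FF'$ is a model for~$E\FF'$, it suffices to look at the
  projection $(E\FF\times E\FF')/G\to B\FF$.
  By induction over the $G$-cells of~$E\FF$, we only have to show that
  $(G/K\times E\FF')/G=E\FF'/K$ is $\F_p$-acyclic for~$K\in\FF$.
  All closed subgroups of~$K'$ have contractible fixed point sets in~$E\FF'$.
  Therefore $E\FF'$ is $K'$-contractible, and $E\FF'/K'$ is contractible.
  Its quotient by~$K/K'$ is $\F_p$-acyclic by the transfer.
\end{proof}

\section{Toric varieties defined by weights}\label{weights}

\noindent
We use a variant of the Cox construction~\cite{Cox} and of the bunches of cones
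of Berchtold--Hausen~\cite{BerchtoldHausen}.
Because we impose fewer conditions on the weights than is usual, we include the proofs.
For background on toric varieties see \cite{Fulton} or~\cite{CLS}.

Let $G$ be a compact torus with character lattice~$L$.
A \emph{weight system} consists of characters~$w_a\in L$, indexed by a finite set~$\cA$,
and a non-empty collection~$\cB$ of subsets of~$\cA$ such that
\begin{enumerate}
\item every~$a\in\cA$ lies in some~$A\in\cB$, and
\item for all~$A$,~$B\in\cB$ there are positive real numbers $c_a$,~$c'_a$ with
  \begin{equation}\label{overlap}
    \sum_{a\in A}c_a\,w_a=\sum_{a\in B}c'_a\,w_a.
  \end{equation}
\end{enumerate}
It is \emph{polarized} by~$\theta\in L\otimes\Q$ if for every~$A\in\cB$ one can write
$\theta$ as a combination of the~$w_a$, $a\in A$, with positive coefficients.
The \emph{family of the weight system} is the one generated by the groups
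\begin{equation}
  H_A=\bigcap_{a\in A}\ker w_a\subset G,\qquad A\in\cB.
\end{equation}

Let $M=\{x\in\Z^\cA:\sum_a x_aw_a=0\}$, let $N$ be the dual lattice, and
let $v_a\in N$ be the coordinate function~$x\mapsto x_a$. For any~$A\subset\cA$ we set
\begin{equation}
  \sigma_A=\cone(v_a:a\notin A)\subset N_\R.
\end{equation}

\begin{lemma}\label{fan}
  The cones~$\sigma_A$, $A\in\cB$, and their faces form a fan~$\Sigma$, and
  $\sigma_{A_1}\cap\dots\cap\sigma_{A_l}=\sigma_{A_1\cup\dots\cup A_l}$
  for~$A_1$,~\ldots,~$A_l\in\cB$.
\end{lemma}

\begin{proof}
  Extend the coefficients in~\eqref{overlap} by zero and put $x=c'-c\in M_\R$.
  For~$a\notin A$ we have $\pair{x,v_a}\ge0$, with equality iff~$a\notin B$.
  Similarly, for~$a\notin B$ we have $\pair{x,v_a}\le0$, with equality iff~$a\notin A$.
  Hence $\sigma_A\cap\sigma_B=\sigma_{A\cup B}$ is a face of both cones.
  Keeping $A=A_1$ fixed and adding the vectors~$x$ for~$B=A_2$,~\ldots,~$A_l$
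  gives the general formula. Taking all members of~$\cB$, we see that
  $\sigma_\cA=0$ is a face of~$\sigma_A$, so the cones are strictly convex.
\end{proof}

The kernel of the surjection~$\R^\cA\to N_\R$, $e_a\mapsto v_a$, consists of the vectors
$(\pair{\gamma,w_a})_a$ with~$\gamma\in\Hom(L,\R)$. Thus $\Sigma$ is complete iff
for every~$y\in\R^\cA$ there are $\gamma$ and~$A\in\cB$ such that
\begin{equation}\label{complete}
  \pair{\gamma,w_a}\le y_a\quad\hbox{for all $a\in\cA$, with equality for~$a\in A$.}
\end{equation}
If the system is polarized by~$\theta$, consider the rational polyhedron
\begin{equation}\label{polyhedron}
  P=\Bigl\{x\in\R_{\ge0}^\cA:\sum_a x_aw_a=\theta\Bigr\}.
\end{equation}
For each~$A\in\cB$ it contains a point with support~$A$. It therefore
is full-dimensional in a translate of~$M_\R$, and $\sigma_A$ is its normal cone at that point.
So $\Sigma$ is a subfan of the normal fan of~$P$.
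In particular, $X_\Sigma$ is projective if $\Sigma$ is also complete.

The torus~$G$ acts on~$\C^\cA$ via the weights~$w_a$. It preserves the open sets
\begin{equation}
  U_A=\{z\in\C^\cA:z_a\ne0\hbox{ for all }a\in A\}
  \qquad\hbox{and}\qquad
  U=\bigcup_{A\in\cB}U_A.
\end{equation}
The assignment~$e_a\mapsto v_a$ defines a $G$-invariant toric morphism~$U\to X_\Sigma$.

\begin{lemma}\label{quotient}
  The induced map~$U/G\to X_\Sigma$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
  We compare the open covers by the sets $U_A/G$ and by the affine toric
  varieties~$X_{\sigma_A}$, $A\in\cB$. By Lemma~\ref{fan} and~\cite[Cor.~4K.2]{Hatcher}
  it is enough to show that $U_A/G\to X_{\sigma_A}$ is a homotopy equivalence
  whenever $A$ is a union of members of~$\cB$.

  Multiplying the coordinates~$z_a$, $a\notin A$, by~$t\in[0,1]$ deforms $U_A$
  onto~$(\C^*)^A$. On~$X_{\sigma_A}$ this corresponds to the $1$-parameter subgroup
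  given by~$\sum_{a\notin A}v_a$, a point in the relative interior of~$\sigma_A$.
  It deforms $X_{\sigma_A}$ onto the closed orbit, which is the algebraic torus
  with character lattice
  \begin{equation*}
    \sigma_A^\perp\cap M=\ker(\Z^A\to L).
  \end{equation*}
  This is also the character lattice of the compact torus~$(S^1)^A/G$,
  a deformation retract of~$(\C^*)^A/G$. The claim follows.
\end{proof}

For~$m\ge1$, the \emph{$m$-fold repetition} of a weight system has the index
set $\cA\times\{1,\dots,m\}$ and the weights~$w_{(a,j)}=w_a$. Its distinguished subsets
are those which project bijectively onto a member of~$\cB$.
This is again a weight system, with the same family.
(The operation goes back to Ewald~\cite{Ewald}.)
Polarizations are clearly preserved. So is completeness: given $(y_{a,j})$,
apply \eqref{complete} to~$y_a=\min_j y_{a,j}$.

\begin{proposition}\label{stable}
  Let $\FF$ be the family of a weight system, and let $X^{(m)}$ be the toric variety
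  defined by its $m$-fold repetition. Then there is a $(2m-1)$-connected
  map~$X^{(m)}\to B\FF$.
\end{proposition}

\begin{proof}
  Let $U\subset(\C^m)^\cA$ be the open set belonging to the repetition.
  For a closed subgroup~$H\subset G$, let $\cA^H$ be the set of all~$a$
  such that $w_a$ is trivial on~$H$. Then $U^H=U\cap(\C^m)^{\cA^H}$.
  This is non-empty iff $\cA^H$ contains a member of~$\cB$, that is, iff~$H\in\FF$.
  In this case $U^H$ contains $(\C^m\setminus0)^{\cA^H}$,
  and its complement in~$(\C^m)^{\cA^H}$ is a union of coordinate subspaces of real
  codimension at least~$2m$. Hence $U^H$ is $(2m-2)$-connected.

  Being a smooth $G$-manifold, $U$ is a $G$-CW~complex~\cite{Illman}.
  We obtain a model for~$E\FF$ from it by successively killing the homotopy groups
  of the sets~$U^H$, $H\in\FF$, and this only requires
  cells~$G/H\times D^n$ with~$n\ge2m$. So $B\FF$ arises from~$U/G\simeq X^{(m)}$
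  by attaching cells of dimension at least~$2m$.
\end{proof}

\section{Highly connected toric varieties}\label{proof-connected}

\noindent
Fix~$k\ge1$. We prove Theorem~\ref{connected} by constructing
a $2k$-connected complete toric variety.

Let $I$ be the set of edges of the complete graph on $2k+1$~vertices, and $r=|I|$.
For each vertex consider the set of edges containing it, and let $\cS$ be the collection
of these sets. They cover~$I$, and
\begin{gather}
  \label{meet}
  \hbox{any two members of~$\cS$ intersect,}\\
  \label{avoid}
  \hbox{any $k$~elements of~$I$ are avoided by some member of~$\cS$.}
\end{gather}
We work with $G=(S^1)^I$ and~$L=\Z^I$, and we write $w(j)$ for the $j$-th coordinate
of~$w\in\R^I$.

\subsection{Step~1}

We first construct complete fans. For~$i\in S\in\cS$ we say that $w\in\R^I$ has
\emph{type~$(i,S)$} if
\begin{equation}
  w(j)<0\ \hbox{ for $j\in S\setminus\{i\}$,}\qquad
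  w(j)=0\ \hbox{ for $j\notin S$,}\qquad
  \sum_{j\in I}w(j)>0.
\end{equation}
Then $w(i)>\sum_{j\ne i}|w(j)|$. Set
\begin{equation}
  \cA=\{\,(i,S,s): i\in S\in\cS,\ 0\le s\le r\,\},
\end{equation}
and write $a=(i(a),S(a),s(a))$. We call $s(a)$ the \emph{colour} of~$a$.
A non-empty set~$A\subset\cA$ is \emph{closed} if $a\mapsto i(a)$ is injective on~$A$
and its image~$I(A)$ contains $S(a)$ for all~$a\in A$.
Let $\cB$ be the collection of minimal closed sets.
For example, it contains the sets
\begin{equation}\label{basic}
  A(S,s)=\{\,(i,S,s):i\in S\,\},
\end{equation}
which cover~$\cA$. For a closed set~$A$, draw an arrow from~$i(a)$ to each other
element of~$S(a)$, for all~$a\in A$. The elements reachable from a given one
define a closed subset of~$A$. Hence for~$A\in\cB$ this directed graph on~$I(A)$
is strongly connected.

\begin{lemma}\label{complete-fan}
  Choose $w_a\in\Z^I$ of type~$(i(a),S(a))$ for each~$a\in\cA$.
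  These weights and~$\cB$ form a weight system, and its fan is complete.
\end{lemma}

\begin{proof}
  Let $A\in\cB$. The vectors~$w_a$, $a\in A$, are supported on~$I(A)$.
  They are the rows of a square matrix~$D(1-Q)$, where $D$ is a positive diagonal matrix
  and $Q$ is non-negative with row sums less than~$1$. By strong connectedness,
  all entries of the inverse~$(1+Q+Q^2+\cdots)D^{-1}$ are positive.
  So each basis vector~$e_j$, $j\in I(A)$, is a combination of the~$w_a$, $a\in A$, with
  positive coefficients. For $A$,~$B\in\cB$ the sets $I(A)$ and~$I(B)$ contain members
  of~$\cS$. They meet by~\eqref{meet}, and this gives~\eqref{overlap}.

  To verify~\eqref{complete} we use the fixed point argument familiar from
  discounted dynamic programming, \cf~\cite{Shapley}. Given~$y\in\R^\cA$, define
  $\Phi\colon\R^I\to\R^I$ by
  \begin{equation*}
    \Phi(\gamma)_i=\min_{i(a)=i}\,\frac1{w_a(i)}\Bigl(y_a-\sum_{j\ne i}w_a(j)\,\gamma_j\Bigr).
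  \end{equation*}
  This is a contraction for the maximum norm. Its fixed point~$\gamma$ satisfies
  $\pair{\gamma,w_a}\le y_a$ for all~$a$, and for each~$i\in I$ we can choose an~$a$
  with~$i(a)=i$ for which equality holds. The chosen elements form a closed set,
  which contains a member of~$\cB$.
\end{proof}

For~$k=1$ and a single colour one obtains the fan over a triangular prism,
with its three quadrilateral cones given by the sets~\eqref{basic}.
This is the shape of Eikelberg's example, whose Gale dual picture
can be found in~\cite{BerchtoldHausen}.

\subsection{Step~2}

The group~$H_A$ is the product of~$(S^1)^{I\setminus I(A)}$ and a finite group
whose order is the determinant of the matrix in the preceding proof.
These finite groups can create torsion in low degrees.
The purpose of the colours is to prevent this.

\begin{lemma}\label{coprime}
  There are vectors~$u_a\in\Z^I$ of type~$(i(a),S(a))$ such that the integers
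  \begin{equation*}
    \delta_A=\det\bigl(u_a(j)\bigr)_{a\in A,\,j\in I(A)},\qquad A\in\cB,
  \end{equation*}
  are pairwise coprime.
\end{lemma}

Here and below we match rows and columns via~$a\mapsto i(a)$.

\begin{proof}
  Let $z_a(j)$ be independent variables for~$a\in\cA$ and~$j\in S(a)$, and let
  $z_a(j)=0$ otherwise. For~$A\in\cB$ write $Z_A=(z_a(j))_{a\in A,\,j\in I(A)}$ and
  $\chi_A=\det(\lambda+Z_A)$.

  We claim that $\chi_A$ is irreducible in~$\Q[\lambda,z]$. (This is essentially
  an old result of Frobenius.) After shifting the diagonal variables by~$\lambda$,
  it suffices to consider $\det Z_A$. Every variable in~$Z_A$ occurs in this
  determinant because every arrow lies on a directed cycle.
  The determinant is linear in each row and in each column. In a factorization into two
  factors, each row and each column therefore belongs to exactly one of them.
  Row~$a$ and column~$j$ belong to the same factor if~$j\in S(a)$.
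  By connectedness, one factor is constant, as claimed.

  For distinct $A$,~$B\in\cB$ there is an~$a\in A\setminus B$, and the
  variables~$z_a(j)$ occur in~$\chi_A$, but not in~$\chi_B$.
  So the resultant of $\chi_A$~and~$\chi_B$ with respect to~$\lambda$ is a non-zero
  polynomial in~$z$. The condition that each~$z_a$ have type~$(i(a),S(a))$
  defines a non-empty open cone. We choose an integral point in it at which
  none of these resultants vanishes.

  Now the polynomials $f_A(t)=\det(1+tZ_A)\in\Z[t]$ have constant term~$1$,
  and no two of them have a common root. For~$A\ne B$ the ideal $(f_A,f_B)\subset\Z[t]$
  thus contains a positive integer. Let $t_0$ be the product of such integers
  over all pairs. A prime dividing $f_A(t_0)$ and~$f_B(t_0)$ would divide~$t_0$,
  which is impossible as $f_A(t_0)\equiv1\pmod{t_0}$.
  Hence $u_a=e_{i(a)}+t_0z_a$ is as required.
\end{proof}

Note that $\delta_A\ne0$ by the proof of Lemma~\ref{complete-fan}.
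For each prime~$p$ we define a power~$q_p$ of~$p$ and a colour~$s_p$.
If $p$ divides some~$\delta_A$, then $A$ is unique.
We let $q_p$ be the largest power of~$p$ dividing~$\delta_A$,
and $s_p$ a colour \emph{not} occurring in~$A$. It exists because $|A|\le r$.
For all other primes we set $q_p=1$ and~$s_p=0$. Our final weights are
\begin{equation}\label{final-weights}
  w_a=d_{s(a)}\,u_a,\qquad\hbox{where}\qquad d_s=\prod_{p\colon s_p=s}q_p.
\end{equation}
Let $L_A\subset\Z^{I(A)}$ be the subgroup generated by the~$w_a$, $a\in A$.

\begin{lemma}\label{lattices}
  Let $p$ be a prime.
  \begin{enumerate}
  \item\label{lattices-1} For~$S\in\cS$ one has $L_{A(S,s_p)}\subset q_p\Z^S$.
  \item\label{lattices-2} For~$A\in\cB$ one has $q_p\Z^{I(A)}\subset L_A\otimes\Z_{(p)}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The $p$-part of~$d_s$ is $q_p$ for~$s=s_p$ and $1$ otherwise. This gives the
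  first claim. If $p\nmid\delta_A$, then the~$u_a$, $a\in A$, form a basis
  of~$\Z_{(p)}^{I(A)}$, and the second claim follows as well.
  If $p\mid\delta_A$, then $d_{s(a)}$ is prime to~$p$ for all~$a\in A$.
  So $L_A\otimes\Z_{(p)}$ has index~$q_p$ in~$\Z_{(p)}^{I(A)}$
  and therefore contains $q_p\Z^{I(A)}$.
\end{proof}

\subsection{Step~3}

Let $\FF$ be the family of the weight system~\eqref{final-weights}.
Fix a prime~$p$ and abbreviate $q=q_p$. Let $\cP$ be the collection of all
non-empty unions of members of~$\cS$, and let $\FF'$ be the family generated by the groups
\begin{equation}
  H'_R=\{\,g\in G: g_j^{\,q}=1\hbox{ for all }j\in R\,\},\qquad R\in\cP.
\end{equation}
The quotient~$G/H'_R$ is a product of circles indexed by~$R$.
By~\eqref{avoid} and Lemmas \ref{hocolim}~and~\ref{polyhedral},
the space~$B\FF'$ is $(2k+1)$-connected.

The groups $H_A$ and~$H'_R$ are the annihilators of $L_A$ and~$q\Z^R$, respectively.
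Each $H'_R$ lies in some~$H'_S$ with~$S\in\cS$, and $H'_S\subset H_{A(S,s_p)}$
by Lemma~\ref{lattices}\,\eqref{lattices-1}. Hence $\FF'\subset\FF$.

Conversely, let $A\in\cB$ and $R=I(A)=\bigcup_{a\in A}S(a)\in\cP$.
The group $H_A/(H_A\cap H'_R)$ is Pontryagin dual to~$(L_A+q\Z^R)/L_A$, which
is finite of order prime to~$p$ by Lemma~\ref{lattices}\,\eqref{lattices-2}.
For any closed subgroup~$K\subset H_A$, the group~$K\cap H'_R\in\FF'$
therefore has finite index prime to~$p$ in~$K$. Lemma~\ref{prime-to-p} now gives
\begin{equation}\label{acyclic}
  \tilde H_i(B\FF;\F_p)=0\qquad\hbox{for $i\le 2k+1$ and every prime~$p$.}
\end{equation}

Let $X$ be the toric variety defined by the $(k+1)$-fold repetition of our weight system.
It is complete by Lemma~\ref{complete-fan}, hence simply connected with finitely
generated homology. By Proposition~\ref{stable} and~\eqref{acyclic} we have
$\tilde H_i(X;\F_p)=0$ for~$i\le2k$ and all~$p$, so that $\tilde H_i(X;\Z)=0$
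in the same range. Thus $X$ is $2k$-connected, which proves Theorem~\ref{connected}.
Since $|\cA|=2r(r+1)$, the dimension of~$X$ is
\begin{equation}
  2(k+1)\,r\,(r+1)-r,\qquad r=k(2k+1).
\end{equation}

\section{Projective completions}\label{completions}

\noindent
To prove Theorem~\ref{all-families}, we realize the family
by a quasi-projective toric variety and then complete the latter without
creating new isotropy groups.

\subsection{Step~1}

Let $\FF$ be generated by $H_1$,~\ldots,~$H_s\subset G$, where we include the
trivial group in the list. For each~$j$ choose generators $\chi_1$,~\ldots,~$\chi_l$
of the annihilator of~$H_j$ in~$L$, and let $A_j$ index the characters
\begin{equation}
  (\chi_1,0),\ \dots,\ (\chi_l,0),\ (-\chi_1-\dots-\chi_l,1)\ \in\ L\oplus\Z
\end{equation}
of~$G\times S^1$. Their sum is $\theta=(0,1)$, and their common kernel is~$H_j\times1$.
The disjoint union of the~$A_j$, with distinguished subsets $A_1$,~\ldots,~$A_s$,
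is thus a polarized weight system. Its weights generate $L\oplus\Z$,
and its family is $\FF$, considered as a family in~$G\times S^1$.

Let $(\cA_0,\cB_0)$ be its $2$-fold repetition, with lattices $M$,~$N$, fan~$\Sigma_0$
and polyhedron~$P$ as in~\eqref{polyhedron}. We can transfer any coordinate of a point
of~$P$ to its twin. For each~$a\in\cA_0$ there is therefore a point of~$P$
with support~$\cA_0\setminus\{a\}$, so the equations~$x_a=0$ define distinct facets.
Moreover, each~$a$ is avoided by some member of~$\cB_0$.
It follows that the~$v_a$ span the distinct rays of~$\Sigma_0$, and that
\begin{equation}\label{incidence}
  v_a\in\sigma_A\iff a\notin A\qquad\hbox{for $A\in\cB_0$.}
\end{equation}

\subsection{Step~2}

The next lemma is a relative form of the usual resolution of toric singularities,
\cf~\cite[Sec.~11.1]{CLS}. For a cone~$\tau$ we write $N_\tau=N\cap\lin\tau$.

\begin{lemma}\label{completion}
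  The fan~$\Sigma_0$ is a subfan of a projective fan~$\Sigma$ all of whose cones are of the form
  \begin{equation}\label{shape}
    \sigma=\tau+\cone(V),
  \end{equation}
  where $\tau\in\Sigma_0$, and $V$ is a set of primitive generators of rays
  not in~$\Sigma_0$ which maps injectively to part of a basis of~$N/N_\tau$.
\end{lemma}

\begin{proof}
  Cutting $P$ with the half-space~$\sum_a x_a\le c$ for a large integer~$c$ gives a polytope
  whose normal fan contains~$\Sigma_0$. In what follows we only perform star subdivisions
  at points outside the support of~$\Sigma_0$. They preserve projectivity
  \cite[Sec.~11.1]{CLS} and do not affect~$\Sigma_0$.

  First subdivide all cones not in~$\Sigma_0$ at interior lattice points, in order of
  decreasing dimension. Then every cone has the form~\eqref{shape}, except that $V$ is
  only known to be linearly independent modulo~$\lin\tau$. Call a fan with this
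  property \emph{admissible}. The faces of~$\sigma$ are then the
  cones~$\tau'+\cone(V')$ with $\tau'$ a face of~$\tau$ and~$V'\subset V$.
  Let $\mult\sigma$ be the index of the subgroup of~$N/N_\tau$ generated by~$V$
  in its saturation. It does not increase if $V$ is replaced by a subset.
  We have to make all multiplicities equal to~$1$.

  Among the cones with~$\mult\sigma>1$, choose one for which the pair
  $(\dim\tau,\mult\sigma)$ is lexicographically maximal. There is a lattice point
  \begin{equation*}
    x=u+\sum_{v\in V}c_v\,v,\qquad u\in\lin\tau,\quad 0\le c_v<1,
  \end{equation*}
  with some~$c_v>0$. By adding an element of~$N_\tau$ we may assume that $u$ lies in the
  relative interior of~$\tau$, and after dividing by a positive integer,
  that $x$ is primitive. We subdivide at~$x$.

  Let $\sigma''=\tau''+\cone(V'')$ be a cone containing~$x$. Then $\tau\subset\tau''$,
  and $V''$ contains all~$v$ with~$c_v>0$. Since these coefficients are not integers,
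  $\mult\sigma''>1$. By maximality we get $\tau''=\tau$ and $\mult\sigma''\le\mult\sigma$.
  The new cones inside~$\sigma''$ are spanned by~$x$ and a face~$\tau'+\cone(V')$
  not containing~$x$. The point~$x$ does not lie in the linear span of such a face,
  so the subdivided fan is admissible. Either $\dim\tau'<\dim\tau$,
  or $\tau'=\tau$ and $V'$ omits some~$v$ with~$c_v>0$.
  In the latter case the new cone has multiplicity at most $c_v\mult\sigma''<\mult\sigma$.
  We have thus removed $\sigma$ and only created cones with smaller pairs.
  The process therefore terminates.
\end{proof}

\subsection{Step~3}

Let $\cA_1$ index the rays of~$\Sigma$ not in~$\Sigma_0$, with primitive generators~$v_a$,
and let $\cA=\cA_0\sqcup\cA_1$. We embed $M$ into~$\Z^\cA$ via~$x\mapsto(\pair{x,v_a})_a$ and
write $w'_a$ for the class of~$e_a$ in~$L'=\Z^\cA/M$. Because $\Z^{\cA_0}/M=L\oplus\Z$,
we have a split exact sequence
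\begin{equation}
  0\longrightarrow\Z^{\cA_1}\longrightarrow L'\longrightarrow L\oplus\Z\longrightarrow0.
\end{equation}
So $L'$ is the character lattice of a torus~$G'\cong G\times S^1\times(S^1)^{\cA_1}$.
The subgroup~$G\times S^1$ is the common kernel of the~$w'_a$ with~$a\in\cA_1$,
and on it the~$w'_a$ with~$a\in\cA_0$ restrict to the old weights.

For each maximal cone~$\sigma\in\Sigma$ let $A(\sigma)=\{a\in\cA:v_a\notin\sigma\}$.
These sets cover~$\cA$. Write $\Sigma$ as the normal fan of a rational polytope
with facet inequalities $\pair{x,v_a}+c_a\ge0$. At the vertex corresponding to~$\sigma$,
the left-hand sides form a non-negative vector with support~$A(\sigma)$,
whose class in~$L'\otimes\Q$ is that of~$(c_a)$. Hence the weights~$w'_a$ and the
sets~$A(\sigma)$ form a polarized weight system, with fan~$\Sigma$.

We claim that its family is~$\FF$. Let $\sigma=\tau+\cone(V)$ be maximal and~$a\in\cA_1$.
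If $v_a\in V$, then Lemma~\ref{completion} provides an~$x\in M$ which equals~$1$ on~$v_a$
and vanishes on~$\tau$ and on the rest of~$V$. The relation
$\sum_{a'}\pair{x,v_{a'}}\,w'_{a'}=0$ expresses $w'_a$ as an integral combination
of the weights indexed by~$A(\sigma)$. If $v_a\notin V$, then $a\in A(\sigma)$.
In both cases $w'_a$ is trivial on~$H_{A(\sigma)}$. It follows that
\begin{equation}
  H_{A(\sigma)}=\bigcap_{a\in\cA_0,\ v_a\notin\tau}\ker w_a\ \subset\ G\times S^1.
\end{equation}
Now $\tau$ is a face of~$\sigma_A$ for some~$A\in\cB_0$, and then
$H_{A(\sigma)}\subset H_A$ by~\eqref{incidence}.
Conversely, given $A\in\cB_0$, we can choose $\sigma\supset\sigma_A$, and then
$H_A\subset H_{A(\sigma)}$. This proves the claim.

As a family in~$G'$, the family~$\FF$ has the orbit space $B\FF\times(\CP^\infty)^b$
with $b=1+|\cA_1|$. All repetitions of our weight system are polarized and complete,
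so they define projective toric varieties.
Theorem~\ref{all-families} follows from Proposition~\ref{stable}.

\section{Eilenberg--Mac\,Lane spaces}\label{proof-EM}

\noindent
Let $D$ be a chain complex of lattices in non-negative degrees, and let $\DK(D)$
be the simplicial abelian group associated with it by the Dold--Kan correspondence.
Recall that $\DK_q(D)$ is the direct sum of one copy of~$D_i$ for each monotone
surjection~$[q]\to[i]$. We write $\EM(D)$ for the realization of the simplicial space
\begin{equation}
  q\mapsto B\bigl(\DK_q(D)\otimes S^1\bigr).
\end{equation}
Equivalently, it is the realization of the tensor product of~$\DK(D)$ with a simplicial
abelian group modelling~$K(\Z,2)$. It is therefore a product of Eilenberg--Mac\,Lane spaces,
and $\pi_{i+2}\,\EM(D)=H_i(D)$ naturally in~$D$.
For a lattice~$\Lambda$ placed in degree~$0$ we have $\EM(\Lambda)=B(\Lambda\otimes S^1)$.

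\begin{proposition}\label{EM-family}
  Let $\Gamma_2$,~\ldots,~$\Gamma_k$ be finitely generated abelian groups.
  There are a finitely generated family~$\FF$ of subgroups of a compact torus
  and a $(2k+1)$-connected map
  $B\FF\to K(\Gamma_2,2)\times\dots\times K(\Gamma_k,k)$.
\end{proposition}

\begin{proof}
  Choose a complex~$D$ of lattices in degrees $0$,~\ldots,~$k-1$ with
  $H_i(D)=\Gamma_{i+2}$ for~$i\le k-2$ and $H_{k-1}(D)=0$.
  The target of the map we are looking for is~$\EM(D)$.

  Let $\Delta$ be a simplex with more than $k(k+2)$~vertices.
  Call a face \emph{large} if it misses at most $k$~vertices, and let $\cP$
  be the collection of all non-empty subcomplexes which are unions of large faces.
  Any $k+2$~large faces have a common vertex. By the nerve theorem, every~$R\in\cP$
  is therefore $k$-connected. We regard $R$ as a subset of the set~$I$ of non-empty faces
  of~$\Delta$. Then $\cP$ satisfies the assumption of Lemma~\ref{polyhedral}:
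  to avoid $k$~given faces, delete one vertex from each of them.

  For~$R\in\cP$ let $\tilde C(R)$ be the augmented simplicial chain complex, and consider
  the complex $W(R)=\Hom(\tilde C(R),D)$. We have
  \begin{equation*}
    W_i(R)=D_{i-1}\oplus\bigoplus_{\phi\in R}D_{i+\dim\phi},
  \end{equation*}
  where the first summand belongs to the empty face. Restriction to a smaller member
  of~$\cP$ is the evident projection. Since $\tilde C(R)$ is homotopy equivalent to a complex
  in degrees at least~$k+1$, the complex~$W(R)$ is exact in non-negative degrees.
  Hence the truncated complex~$F(R)$ with
  \begin{equation}\label{resolution}
    F_i(R)=W_{i+1}(R)=D_i\oplus\bigoplus_{\phi\in R}D_{i+1+\dim\phi},\qquad i\ge0,
  \end{equation}
  is a natural resolution of the lattice~$\Lambda(R)$ of cycles in~$W_0(R)$.
  Restriction to the empty face gives a natural chain map~$F(R)\to D$.

  Set $G_R=\Lambda(R)\otimes S^1$ and~$G=G_\Delta$. The restriction~$G\to G_R$ is surjective
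  because $F_0(\Delta)\to F_0(R)$ is so. Let $H_R$ be its kernel.
  Since $\Lambda(R)$ is a direct summand of~$W_0(R)$, the torus~$G_R$ embeds into
  $W_0(R)\otimes S^1=\prod_{\phi\in R}D_{\dim\phi}\otimes S^1$.
  So $H_R$ consists of the elements of~$G$ whose components at all~$\phi\in R$ are trivial,
  and $H_{R\cup R'}=H_R\cap H_{R'}$. Let $\FF$ be the family generated by these groups.
  Lemma~\ref{hocolim} gives
  \begin{equation}\label{comparison}
    B\FF\simeq\hocolim_{R\in\cP}\EM(\Lambda(R))
    \simeq\hocolim_{R\in\cP}\EM(F(R))\longrightarrow\EM(D).
  \end{equation}

  Homotopy colimits commute with realization, so we can examine the last map in each
  simplicial degree~$q$. By~\eqref{resolution}, there are lattices~$\Lambda_{\phi,q}$ such that
  \begin{equation*}
    \DK_q(F(R))=\DK_q(D)\oplus\bigoplus_{\phi\in R}\Lambda_{\phi,q},
  \end{equation*}
  naturally in~$R$. In degree~$q$ our map is thus the projection
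  \begin{equation*}
    B\bigl(\DK_q(D)\otimes S^1\bigr)\times
    \hocolim_{R\in\cP}\prod_{\phi\in R}B(\Lambda_{\phi,q}\otimes S^1)
    \longrightarrow B\bigl(\DK_q(D)\otimes S^1\bigr).
  \end{equation*}
  The second factor is $(2k+1)$-connected by Lemma~\ref{polyhedral}.
  The spectral sequence of the skeletal filtration now shows that the relative homology
  of the map~\eqref{comparison} vanishes in degrees at most~$2k+1$.
  As both sides are simply connected, the map is $(2k+1)$-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{EM}]
  Proposition~\ref{EM-family} and Theorem~\ref{all-families} give the claim for
  one value of~$b$. Multiplying $X$ by~$\CP^k$ increases $b$ by one.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{universal}]
  Take $k\ge\max(2,\dim Y)$. For~$2\le i\le k$ choose $n_i$~generators of the
  group~$H^i(Y;\Gamma)$. They define a map from~$Y$ to~$\prod_iK(\Gamma^{n_i},i)$,
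  which we extend by the constant map to~$(\CP^\infty)^b$.
  For dimension reasons it lifts, up to homotopy, to the variety~$X$ of Theorem~\ref{EM}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quasi-projective}]
  Let $X$ be as in Theorem~\ref{EM}. Since $H^2(X;\Z)=\Pic X$ \cite[Sec.~3.4]{Fulton},
  the map~$X\to(\CP^\infty)^b$ is given by $b$~line bundles associated with
  invariant Cartier divisors. The corresponding principal $(\C^*)^b$-bundle is a
  quasi-projective toric variety. It is the homotopy fibre of~$X\to(\CP^\infty)^b$
  and therefore has a $(k+1)$-connected map to~$\prod_iK(\Gamma_i,i)$.
\end{proof}

We end with the problem left open above. Each ray added in Lemma~\ref{completion}
is a Cartier divisor and contributes one factor~$\CP^\infty$.
In Section~\ref{proof-connected} no such rays were needed because the fan was complete from
the start, and because the weights could be chosen congruent to basis vectors
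in Lemma~\ref{coprime}. We have no substitute for this in the case of a general family.

\begin{question}
  Does Theorem~\ref{EM} hold with~$b=1$ for projective toric varieties,
  and with~$b=0$ for complete ones? In particular, can $K(\Z,3)$ be approximated
  by complete toric varieties?
\end{question}

\end{document}
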